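\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{ex}[dfn]{Example}
\newtheorem*{dfn*}{Definition}
\newtheorem*{rem*}{Remark}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\id}{id}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
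\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\emb}{\rightsquigarrow}
\newcommand{\hf}{\tfrac12}

\begin{document}
\title{Strongly self-absorbing $\Cstar$-dynamical systems of compact groups: reduction to the purely infinite case and the classification of circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Izumi and Ohara have begun to classify strongly self-absorbing actions of compact groups by equivariant $KK$-theory, which determines the isometrically shift-absorbing ones. In this paper, we study arbitrary strongly self-absorbing actions up to conjugacy. For every second countable compact group, we show that such an action is determined by its $\Oi$-stabilization and by the $\mathrm W^*$-dynamical systems attached to the extreme traces of its fixed point algebra. For the circle group we obtain a complete invariant. It consists of the equivariant $KK$-class, the inverse temperatures of the KMS states, and two $\Cstar$-algebras and two semigroups describing the ground and ceiling states. Neither result assumes the UCT, equivariant $\cZ$-stability, or simplicity of the crossed product.
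\end{abstract}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Strongly self-absorbing $\Cstar$-algebras were singled out by Toms and Winter \cite{TW}, and under the UCT they form a short and explicit list. Szab\'o \cite{Sz1,Sz2} carried the notion over to group actions. For a compact group $G$, a unital separable $G$-$\Cstar$-algebra $D$ is \textit{strongly self-absorbing} if $\id\otimes 1\colon D\to D\otimes D$ is approximately unitarily equivalent, by invariant unitaries, to an equivariant isomorphism. We say that $D$ \textit{absorbs} $E$ if $D\otimes E$ is conjugate to $D$.

Izumi and Ohara \cite{IO} asked for a classification of these actions. They formulated a conjecture describing the $KK^G$-classes in the bootstrap category, proved it for finite groups whose elements have prime-power order, and obtained partial results for $U(1)$ and $SU(2)$. By the theorem of Gabe and Szab\'o \cite{GS}, the $KK^G$-class determines the action if it is an isometrically shift-absorbing action on a Kirchberg algebra.

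For connected groups, the most familiar strongly self-absorbing actions are not of this kind. They are the product type actions on UHF algebras, which underlie the equivariant Dixmier--Douady theory of Evans and Pennig \cite{EP}. Their fixed point algebras have many ideals and many traces, and they need not be equivariantly $\cZ$-stable \cite{Sz2}. Handelman and Rossmann \cite{HR} classified product type actions among themselves, but the abstract classification theorems known to us do not apply to them. Those theorems require isometric shift-absorption \cite{GS}, which for a compact group acting on a simple algebra forces the fixed point algebra to be simple (see \cite{Iz}), or else a strongly outer action of a countable group \cite{SO}.

Our first result makes no assumption on the group or on the action. It reduces the classification to the $\Oi$-stable case and to von Neumann algebras. Here $\Oi$ carries the trivial action. Let $\mathbb E\colon D\to D^G$ be the averaging map. For a tracial state $\tau$ of $D^G$, let $M_\tau=\pi_{\tau\circ\mathbb E}(D)''$, with its natural $G$-action. Let $\mathcal W(D)$ be the set of conjugacy classes of the $M_\tau$ with $\tau$ extreme.

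\begin{maintheorem}[Theorem \ref{reduction}]\label{A}
Let $G$ be a second countable compact group, and let $D$ and $E$ be strongly self-absorbing $G$-$\Cstar$-algebras. Then $D$ absorbs $E$ if and only if
\begin{itemize}
\item[$(1)$] $D\otimes\Oi$ absorbs $E$, and
\item[$(2)$] for every extreme tracial state $\tau$ of $D^G$, there is a unital equivariant $*$-homomorphism $E\to M_\tau$.
\end{itemize}
Consequently, $D$ and $E$ are conjugate if and only if $D\otimes\Oi$ and $E\otimes\Oi$ are conjugate and $\mathcal W(D)=\mathcal W(E)$.
\end{maintheorem}

For $G=\T=U(1)$ we also solve the two remaining problems, and arrive at a concrete invariant.

\begin{dfn*}
Let $(D,\alpha)$ be a unital $\T$-$\Cstar$-algebra and put $D(j)=\{x\in D\mid\alpha_z(x)=z^jx\}$. Let $J_j$ be the closed span of $D(j)^*D(j)$, which is an ideal of $D^\T$. Set
\[I^\pm=\overline{\sum_{j\ge1}J_{\mp j}},\qquad D^\pm=D^\T/I^\pm,\qquad \Gamma_D^\pm=\{j\ge0\mid J_{\pm j}\not\subset I^\pm\}.\]
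An invariant state $\vp$ is \textit{$\beta$-KMS} if $\vp(xx^*)=e^{-\beta j}\vp(x^*x)$ for all $j\in\Z$ and $x\in D(j)$. Let $X_D\subset\R$ be the set of $\beta$ for which such a state exists.
\end{dfn*}

The states of $D^+$ and $D^-$ are the ground and ceiling states of $D$, and $\Gamma_D^\pm$ records the energy levels of their representations. Suppose that the action is faithful and strongly self-absorbing. We will see that either $D^+=0$ and $\Gamma_D^+=\emptyset$, or $D^+$ is a strongly self-absorbing $\Cstar$-algebra (possibly $\C$) and $\Gamma_D^+$ is a cofinite submonoid of $\Z_{\ge0}$. The same holds for the other sign.

\begin{maintheorem}[Theorem \ref{circle}]\label{B}
Two faithful strongly self-absorbing $\T$-$\Cstar$-algebras $D$ and $E$ are conjugate if and only if there is a $KK^\T$-equivalence between them sending $[1_D]$ to $[1_E]$, and
\[X_D=X_E,\qquad D^\pm\cong E^\pm,\qquad\Gamma_D^\pm=\Gamma_E^\pm.\]
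\end{maintheorem}

\begin{rem*}
\begin{itemize}
\item[(1)] A nontrivial circle action is a faithful action of a quotient circle, so Theorem \ref{B} covers all nontrivial strongly self-absorbing circle actions.
\item[(2)] If $D$ and $E$ lie in the equivariant bootstrap class and have trivial $K_1^\T$, then by \cite[Section 6]{IO} the $KK$-condition says that $S_D=S_E$. Here $S_D$ is the set of elements of $R(\T)$ that become invertible in $K_0^\T(D)$. The set $S_D$ alone does not classify, even for actions on the CAR algebra (Example \ref{UHF}).
\item[(3)] For the trivial group, Theorem \ref{A} recovers Winter's theorem that strongly self-absorbing $\Cstar$-algebras are $\cZ$-stable \cite{Wi}. Together with the Kirchberg--Phillips theorem, it also recovers Schafhauser's theorem that the finite ones are determined by their unital $KK$-class \cite{Sch}.
\item[(4)] We treat the $KK^G$-class as a given invariant, and neither use nor settle the conjecture of \cite{IO}. We do not classify the $\Oi$-stable actions of groups other than $\T$, and we do not determine the range of the invariant in Theorem \ref{B}.
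\end{itemize}
\end{rem*}

Both theorems rest on one construction. Suppose that $E$ acts on all of $D$ except for a small remainder. We take many tensor copies of this situation, and show that the remainder can then be covered by a Cuntz--Toeplitz algebra commuting with $E$ on the overlap. This replaces the extension theory used in \cite{Sch}, and it works in the presence of ideals. Several ingredients come from earlier work. Order zero maps that are large in trace were used by Sato, White and Winter \cite{SWW}. The join is modelled on the generalized dimension drop algebras of R{\o}rdam and Winter \cite{RW}, and slow cutoffs go back to Voiculescu \cite{Vo}. The inequalities \eqref{winter} are a form of Winter's trick in \cite{Wi}. Lemma \ref{traces} is a variant of the partitions of unity of \cite{CETWW}, and Lemma \ref{dichotomy} follows the theory of the chemical potential \cite{AHKT}.

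The paper is arranged as follows. Section 1 collects basic facts on strongly self-absorbing actions and their fixed point algebras. In Section 2, we introduce cones and show how to glue them. In Section 3, we carry out the construction described above and obtain an absorption criterion. Section 4 contains the proof of Theorem \ref{A}. In Section 5, we prove Theorem \ref{B} and give applications and examples.

\section{Preliminaries}

\subsection{Strongly self-absorbing actions}

Throughout, $G$ is a second countable compact group. A \textit{$G$-algebra} is a unital $G$-$\Cstar$-algebra, and a \textit{morphism} is a unital equivariant $*$-homomorphism. We count $\C$ as strongly self-absorbing. The algebras $M_N$, $\K$, $\cZ$ and $\Oi$ carry the trivial action.

We write $A_\infty$ for the algebra of elements of $\ell^\infty(A)/c_0(A)$ with continuous orbit. For separable $A$, we write $A\emb A'$ if there is a morphism $A\to A'_\infty$. The usual reindexing argument shows that this relation is transitive. Equivariant completely positive contractive (c.p.c.) maps defined on a separable nuclear $G$-algebra lift to equivariant c.p.c.\ maps, by the Choi--Effros theorem and averaging.

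\begin{prp}[cf. {\cite[Sections 3 and 4]{Sz1}}]\label{szabo}
Let $D$ and $E$ be strongly self-absorbing $G$-algebras.
\begin{itemize}
\item[$(1)$] $D$ is simple and nuclear, and is conjugate to $D^{\otimes n}$ for $1\le n\le\infty$.
\item[$(2)$] If $A$ absorbs $E$, then any two morphisms $E\to A$ are approximately unitarily equivalent by unitaries of $A^G$.
\item[$(3)$] $D$ absorbs $E$ if and only if $E\emb D$.
\end{itemize}
\end{prp}

In \cite{Sz1} these statements involve almost invariant unitaries and strong cocycle conjugacy. For compact $G$, averaging and polar decomposition show that an almost invariant unitary is close to an invariant one, and that a cocycle uniformly close to a coboundary is a coboundary. This gives the form above. In (3), a morphism $E\to D_\infty$ can be moved into the commutant of $D$ because $D\cong D^{\otimes\infty}$. Note that $D$ and $E$ are conjugate if each absorbs the other.

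In the rest of the paper, $D$ and $E$ are strongly self-absorbing $G$-algebras and $B=D^G$. The algebra $B$ is nuclear.

\subsection{The fixed point algebra}

We freely identify $D^{\otimes m}$ with $D$ by an equivariant isomorphism. In particular, $a\otimes b$ is regarded as an element of $B$ for $a,b\in B$. By Proposition \ref{szabo} (2), the effect on traces, closed ideals and Cuntz classes does not depend on the isomorphism, and the factor embeddings and the permutations of factors act trivially on all three. Thus $[a][b]=[a\otimes b]$ makes the Cuntz semigroup $\Cu(B)$ a commutative ordered semiring with unit $1=[1_B]$.

\begin{lem}\label{points}
\begin{itemize}
\item[$(1)$] A tracial state $\tau$ of $B$ is extreme if and only if $\tau(a\otimes b)=\tau(a)\tau(b)$ for all $a,b\in B$. In particular, the extreme tracial states form a compact set.
\item[$(2)$] If $\mathfrak m$ is a maximal ideal of $B$ and $a\otimes b\in\mathfrak m$, then $a\in\mathfrak m$ or $b\in\mathfrak m$.
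\item[$(3)$] Every finite dimensional irreducible representation of $B$ is a character.
\end{itemize}
\end{lem}
\begin{proof}
(1) Let $\tau$ be extreme and $0\le b\le1$. The trace $a\mapsto\tau(a\otimes b)$ is dominated by $\tau$, so it equals $\tau(b)\tau$. Conversely, let $\tau=\int\sigma\,d\mu(\sigma)$ be multiplicative, with $\mu$ supported on the extreme tracial states. Then $\int\sigma(a)^2d\mu=\tau(a\otimes a)=\tau(a)^2$ for self-adjoint $a$, so $\mu$ is a point mass.

(2) If $b\notin\mathfrak m$, then $\{a\mid a\otimes b\in\mathfrak m\}$ is a proper ideal containing $\mathfrak m$.

(3) If $B/\mathfrak m\cong M_k$, then $B\otimes1$ and $1\otimes B$ give two commuting unital copies of $M_k$ in $M_k$. Hence $k=1$.
\end{proof}

We use the following standard facts on Cuntz comparison in a $\Cstar$-algebra $A$.
\begin{itemize}
\item[(C1)] If $a\precsim b$ and $\ve>0$, then $(a-\ve)_+=z^*z$ for some $z$ with $zz^*\in\overline{bAb}$.
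\item[(C2)] If $a\precsim b$ modulo an ideal $I$, then $[a]\le[b]+[c]$ for some $c\in(I\otimes\K)_+$ \cite{CRS}.
\item[(C3)] If $A$ is $\Oi$-stable and $a$ lies in the ideal generated by $b$, then $a\precsim b$ \cite{KR}.
\item[(C4)] Let $A$ be unital and exact, $b$ full, and $k\,d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$. Then for each $\ve>0$ there is $N\ge1$ with $kN[(a-\ve)_+]\le N[b]$. This follows from \cite[Proposition 2.1]{OPR}, since lower semicontinuous dimension functions on $A$ come from traces \cite{BH,Ha}.
\end{itemize}

For positive contractions $h,h'\in B$, put
\[h\vee h'=\max(h\otimes1,1\otimes h')\in B,\]
using the functional calculus of commuting elements. Write $h^{\vee n}=h\vee\dots\vee h$. Then $(r-h\vee h')_+$ is Cuntz equivalent to $(r-h)_+\otimes(r-h')_+$, and $(h\vee h'-r)_+$ dominates both $(h-r)_+\otimes1$ and $1\otimes(h'-r)_+$.

Let $\eta>0$, $p=(h-\eta)_+$ and $d=(\eta-h)_+$. The $n$ elements $d\otimes\dots\otimes p\otimes\dots\otimes d$ are orthogonal to each other and to $d^{\otimes n}$, and they are supported where $h^{\vee n}>0$. Moreover, $h^{\vee n}+d^{\otimes n}$ is invertible. Therefore
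\begin{equation}\label{winter}
[d]^n+n[p][d]^{n-1}\le1,\qquad n[p][d]^{n-1}\le[h^{\vee n}],\qquad 1\le[h^{\vee n}]+[d]^n.
\end{equation}

\section{Joins and cones}

The \textit{join} of two nuclear $G$-algebras is
\[A\star A'=\{f\in C([0,1],A\otimes A')\mid f(0)\in A\otimes1,\ f(1)\in1\otimes A'\}.\]
The next lemma is contained in \cite{Sz2} when $E$ is equivariantly $\cZ$-stable. We need it without that assumption.

\begin{lem}\label{path}
For each finite set $F\subset E$ and $\ve>0$, there is a path of unitaries $(u_t)_{t\in[0,1]}$ in $(E\otimes E)^G$ with $u_0=1$ and $\|u_1(x\otimes1)u_1^*-1\otimes x\|<\ve$ for $x\in F$. Consequently, $E\emb E\star E$.
\end{lem}
\begin{proof}
Let $u\in E^G$ be a unitary and $z=u\otimes u^*$. We claim that $z^2$ is homotopic to $1$ in $(E\otimes E)^G$. It suffices to check this in the sequence algebra of $(E\otimes E)^G$. The flip exchanges $z$ and $z^*$, so that algebra contains a unitary $w$ with $wzw^*=z^*$. Let $\T_+$ be the open upper half circle. The formula $e_{ij}\otimes g\mapsto w^ig(z)w^{-j}$, for $i,j\in\{0,1\}$, defines a $*$-homomorphism on $M_2(C_0(\T_+))$. Take $f\colon\T\to\T$ of degree one with $f=1$ outside $\T_+$. The null-homotopic unitary $\operatorname{diag}(f,\bar f)$ is sent to $f(z)f(z^*)^*$, which is homotopic to $z^2$. This proves the claim.

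Now let $u\in(E^{\otimes3})^G$ approximately implement the cyclic permutation $1\mapsto3\mapsto2\mapsto1$ of the factors. Then $u^2\otimes u^{*2}\in(E^{\otimes6})^G$ approximately moves $F$ from the first factor to the second. It is homotopic to $1$ by the claim applied to $E^{\otimes3}$. To get the required path, apply $\id\otimes\mu$, where $\mu\colon E^{\otimes5}\to E$ is an isomorphism with $\mu(x\otimes1)$ close to $x$ for $x\in F$.

Finally, the morphisms $x\mapsto(u_t(x\otimes1)u_t^*)_t$ from $E$ to $C([0,1],E\otimes E)$ take $F$ to within $\ve$ of $E\star E$.
\end{proof}

\begin{dfn}
An \textit{$E$-cone} in a $G$-algebra $A$ is a morphism $\Phi\colon\C\star E\to A$. Its \textit{height} is the image of the function $t\mapsto t$. A sequence $(h_\nu)$ of positive contractions in $B$ is \textit{admissible} if it represents the height of an $E$-cone in $D_\infty$. We define $M_N$-cones in $B$ in the same way.
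\end{dfn}

By \cite{WZ}, $E$-cones correspond to equivariant c.p.c.\ maps $\psi$ with $\psi(x)\psi(y)=\psi(1)\psi(xy)$, and the height is $\psi(1)$. We call an equivariant c.p.c.\ map $\psi\colon E\to D$ an \textit{$(F,\delta)$-cone} if
\[\|\psi(x)\psi(y)-\psi(1)\psi(xy)\|\le\delta\qquad(x,y\in F).\]
Thus $(h_\nu)$ is admissible if and only if there are $(F_\nu,\delta_\nu)$-cones $\psi_\nu$ with $\|\psi_\nu(1)-h_\nu\|\to0$, where $\delta_\nu\to0$ and the finite sets $F_\nu$ increase to a dense subset of the unit ball. A cone of height $h$ can be reparametrized to have height $g(h)$, for any continuous $g\colon[0,1]\to[0,1]$ with $g(0)=0$.

We regard $(\C\star E)^{\otimes n}$ as an algebra of sections over $[0,1]^n$. Its fibre at $\theta$ is the tensor product of the copies of $E$ indexed by the $i$ with $\theta_i>0$.

\begin{prp}\label{glue}
\begin{itemize}
\item[$(1)$] There is an $E$-cone in $((\C\star E)^{\otimes n})_\infty$ whose height is the constant sequence $\max_i\theta_i$.
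\item[$(2)$] If $(h_\nu)$ and $(h'_\nu)$ are admissible, then so is $(h_\nu\vee h'_\nu)$.
\item[$(3)$] If $h$ and $h'$ are heights of $M_N$-cones in $B$, then so is $h\vee h'$.
\end{itemize}
\end{prp}
\begin{proof}
There is a morphism $\C\star(E\star E)\to(\C\star E)^{\otimes2}$ sending $f$ to the section
\[(s,t)\mapsto f(\max(s,t))\Bigl(\frac{t}{s+t}\Bigr).\]
Lemma \ref{path} now gives (1) for $n=2$, and the general case follows by induction.

For (2), lift the cone in (1) to c.p.c.\ maps $\kappa_m$. Lift the tensor product of the two given cones to c.p.c.\ maps $\Lambda_\nu\colon(\C\star E)^{\otimes2}\to D\otimes D$. Then $(\Lambda_\nu\circ\kappa_{m(\nu)})_\nu$ defines the required cone if $m(\nu)\to\infty$ slowly enough.

For (3), note that a path from $1$ to the flip unitary gives a unital embedding $M_N\to M_N\star M_N$.
\end{proof}

Cones will be produced from representations as follows.

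\begin{lem}\label{lift}
Let $\mathcal H$ be a nonzero Hilbert module with a unitary representation of $G$ and a unital covariant representation of $D$, and let $\Omega\in\mathcal H$. Suppose that $\sigma\colon E\to\mathcal L(\mathcal H)$ is a unital equivariant $*$-homomorphism, and that each $\sigma(x)$ is the $*$-strong limit of a bounded sequence in $D$. Then there is an admissible sequence with $\|(1-h_\nu)\Omega\|\to0$.
\end{lem}
\begin{proof}
Let $A\subset\ell^\infty(D)$ consist of the sequences with continuous orbit that converge $*$-strongly to an element of $\sigma(E)$. Since $E$ is simple, the limit defines a morphism $A\to E$. It is surjective. Indeed, if $x$ lies in an isotypic component of $E$, we may project a sequence converging to $\sigma(x)$ onto the same component of $D$. The new sequence has continuous orbit, and it has the same limit by dominated convergence.

Choose an equivariant unital completely positive section $\lambda\colon E\to A$. Let $(e_\nu)$ be an invariant quasicentral approximate unit for the kernel of $\Cstar(\lambda(E))\to E$. The maps $(1-e_\nu)^{1/2}\lambda(\cdot)(1-e_\nu)^{1/2}$ are asymptotically order zero. Each $e_\nu$ is a sequence in $B$ converging strongly to $0$. Compose the $\nu$-th map with evaluation at a coordinate $n$ such that $\|e_{\nu,n}\Omega\|<1/\nu$.
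\end{proof}

\section{An absorption criterion}

For a finite dimensional unitary representation $W$ of $G$, let $\cT_W$ be the Cuntz--Toeplitz algebra of $W$, with its quasi-free action. It is the universal unital $\Cstar$-algebra generated by a linear map $S$ on $W$ with $S(\xi)^*S(\zeta)=\langle\xi,\zeta\rangle1$. The main result of this section is the following.

\begin{thm}\label{criterion}
Suppose that there is a morphism $E\to D\otimes\cT_W$, and that there is an admissible sequence $(h_\nu)$ such that, for all large $\nu$,
\begin{equation}\label{small}
1_W\otimes(\hf-h_\nu)_+\precsim1_\C\otimes(h_\nu-\hf)_+\quad\text{in }(\End(W\oplus\C)\otimes D)^G.
\end{equation}
Then $D$ absorbs $E$.
\end{thm}

The theorem is deduced from the next proposition.

\begin{prp}\label{hotel}
If an admissible sequence satisfies \eqref{small} for all large $\nu$, then $\cT_W\star E\emb D$.
\end{prp}
\begin{proof}
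By (C1) and functional calculus, for large $\nu$ there is an invariant $z_\nu\in\operatorname{Hom}(W,\C)\otimes D$ such that $z_\nu z_\nu^*$ is in the hereditary subalgebra of $(h_\nu-\hf)_+$ and
\[z_\nu^*z_\nu=1_W\otimes\min\bigl(1,(3-8h_\nu)_+\bigr).\]
Replace $h_\nu$ by $\min(2h_\nu,1)$. We obtain an $E$-cone $\Phi$ in $D_\infty$, of height $h$, and an equivariant linear map $v\colon W\to D_\infty$ with
\begin{equation}\label{v}
hv(\xi)=v(\xi),\qquad v(\xi)^*v(\zeta)=\langle\xi,\zeta\rangle g(h).
\end{equation}
Here $g\colon[0,1]\to[0,1]$ equals $1$ on $[0,\hf]$. Since $E\cong E\otimes E$, the cone $\Phi$ restricts to two commuting $E$-cones $\Phi'$ and $\Phi''$, both of height $h$.

Let $C$ be the $G$-algebra generated by the ranges of $\Phi$ and $v$. Fix $n\ge4$ and a finite set $F$ of contractions in $E$. The maximal tensor power $C^{\otimes n}$ satisfies $C^{\otimes n}\emb D$. We work in $R=(C^{\otimes n})_\infty$, and write $h_i,v_i,\Phi'_i,\Phi''_i$ for the copies in the $i$-th factor. A function on $[0,1]^n$ will be identified with its value at $(h_1,\dots,h_n)$. The vectors $\xi,\zeta$ below are unit vectors.

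\medskip
\noindent\textit{Step 1. We make $v_m$ almost commute with a single cone.}
Apply Proposition \ref{glue} (1) to $\Phi'_1,\dots,\Phi'_n$ to get an $E$-cone $\Psi$ in $R$ of height $\max_ih_i$. Apply it to the $\Phi''_i$ with $i\ne m$ to get an $E$-cone $\Psi_m$ of height $k_m=\max_{i\ne m}h_i$. The cones $\Psi$ and $\Psi_m$ commute with each other and with all $h_i$, and $\Psi_m$ commutes with $v_m$.

Put $\eta=1/(5n)$ and $g_0(t)=\min(t/\eta,1)$. Define $\psi(x)=\Psi(g_0x)$ and $\psi_m(x)=\Psi_m(g_0x)$ for $x\in E$. Take a path $(u_t)$ as in Lemma \ref{path} for $F$ and $\ve=n^{-2}$. Since $k_m\le\max_ih_i$, the morphism $\Psi\otimes\Psi_m$ factors through the sections over the triangle $\{(s,t)\mid t\le s\}$. The function $(s,t)\mapsto u_{g_0(t)}$ is such a section. Its image $U_m$ is an invariant unitary commuting with all $h_i$. If $f\colon[0,1]\to[0,1]$ is continuous and supported in $[\eta,1]$, then
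\[\|(U_m\psi(x)U_m^*-\psi_m(x))f(k_m)\|\le n^{-2}\qquad(x\in F).\]

Put $w_m(\xi)=U_m^*v_m(\xi)U_m$. Then $w_m$ satisfies \eqref{v} with $h_m$ in place of $h$, and it commutes with $h_i$ for $i\ne m$. Since $v_m$ commutes with $\psi_m(x)$ and $f(k_m)$, we have
\begin{equation}\label{linear}
\|[\psi(x),w_m(\xi)]f(k_m)\|\le2n^{-2}\qquad(x\in F).
\end{equation}

\medskip
\noindent\textit{Step 2. We add up the $w_m$.}
Define a function on $[0,1]^n$ by
\[L(\theta)=\max_i\,\min(i,2n\theta_i)\in[0,n].\]
Roughly speaking, $L$ is the position of the last factor on which $E$ acts. Consider the open sets
\[O_1=\{L<1\},\qquad O_m=\{m-3<L<m,\ \max_{i\ne m}\theta_i>2\eta\}\quad(2\le m\le n).\]
They cover $\{L\le n-3\}$. Indeed, if $1\le L(\theta)\le n-3$, then $\theta_i\ge1/(2n)>2\eta$ for some $i$. The interval $(L(\theta),L(\theta)+3)$ contains at least two integers, and we choose one $m\ne i$. Pick continuous functions $f_m\ge0$ supported in $O_m$ such that $\sum f_m^2\le1$, with equality on $\{L\le n-3\}$.

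On $O_m$ we have $L<m$, which forces $\theta_m<\hf$. Hence $g(h_m)f_m=f_m$. Next put $L_m=\max_{i\ne m}\min(i,2n\theta_i)$. The element $w_m(\xi)$ commutes with $L_m$ and satisfies $h_mw_m(\xi)=w_m(\xi)$. So $Lw_m(\xi)=w_m(\xi)\max(L_m,m)$. Since $L_m<m$ on $O_m$, we get
\begin{equation}\label{eigen}
L\,w_m(\xi)f_m=m\,w_m(\xi)f_m.
\end{equation}
Thus the elements $w_m(\xi)f_m$ have orthogonal ranges for distinct $m$. The equivariant linear map $S(\xi)=\sum_mw_m(\xi)f_m$ therefore satisfies
\[S(\xi)^*S(\zeta)=\langle\xi,\zeta\rangle\sum_mf_m^2,\qquad[L,S(\xi)]=\sum_mw_m(\xi)f_m(m-L).\]
The last sum has norm at most $3$, by orthogonality of the ranges and because $|m-L|\le3$ on $O_m$.

\medskip
\noindent\textit{Step 3. We pass to the limit.}
Put $k=L/n$. It commutes with $\psi(E)$, and for $x,y\in F$ we have
\begin{gather*}
\|[k,S(\xi)]\|\le3/n,\qquad\|(1-k)(S(\xi)^*S(\zeta)-\langle\xi,\zeta\rangle)\|\le3/n,\\
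\|k(1-\psi(1))\|\le1/n,\qquad\|k(\psi(xy)-\psi(x)\psi(y))\|\le1/n,\\
\|k[\psi(x),S(\xi)]\|\le4/n.
\end{gather*}
The first line follows from Step 2. The second holds because $g_0(\max_i\theta_i)=1$ wherever $L\ge1$. In the third line, the terms with $m\ge2$ contribute at most $2/n$ in total by \eqref{linear}, and the term $m=1$ contributes at most $2/n$ by \eqref{eigen}.

Let $n\to\infty$, let $F$ exhaust a dense subset of the unit ball, and reindex. We obtain an invariant positive contraction $k\in D_\infty$, an equivariant c.p.c.\ map $\psi\colon E\to D_\infty$, and an equivariant linear map $S\colon W\to D_\infty$, for which all the above expressions vanish. They generate a $C[0,1]$-algebra with $k$ central. In its fibre at $t$, the map $S$ defines a unital $*$-homomorphism on $\cT_W$ if $t<1$, and $\psi$ is a unital $*$-homomorphism if $t>0$. The two commute if $0<t<1$.

The algebra $\cT_W\star E$ is densely spanned by the functions $f(t)\,a\otimes x$, where $a$ is a $*$-monomial in the generators, $f(0)=0$ unless $x=1$, and $f(1)=0$ unless $a=1$. Send such a function to $f(k)a(S)\psi(x)$. This is a $*$-homomorphism in every fibre, and so defines a morphism $\cT_W\star E\to D_\infty$.
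\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
There are morphisms
\[E\star E\to(D\otimes\cT_W)\star E\to D\otimes(\cT_W\star E).\]
Lemma \ref{path} and Proposition \ref{hotel} give $E\emb D\otimes D$. Now apply Proposition \ref{szabo} (3).
\end{proof}

\section{Reduction to the $\Oi$-stable case}

In this section we prove Theorem \ref{A}.

\begin{thm}\label{reduction}
$D$ absorbs $E$ if and only if $D\otimes\Oi$ absorbs $E$ and there is a morphism $E\to M_\tau$ for every extreme tracial state $\tau$ of $B$. The algebras $D$ and $E$ are conjugate if and only if $D\otimes\Oi$ and $E\otimes\Oi$ are conjugate and $\mathcal W(D)=\mathcal W(E)$.
\end{thm}

The strategy is to apply Theorem \ref{criterion} to the trivial representation $W=\C^2$. We first reduce \eqref{small} to a condition on traces and a fullness condition. We then build cones that are large at the characters, at the other traces, and at the remaining simple quotients, and glue them.

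\subsection{Comparison}

Let $I\subset B$ be the intersection of the kernels of all characters, with $I=B$ if there are none. Fix $N\ge2$. By Lemma \ref{points} (3), an irreducible representation of $B$ that is not a character is infinite dimensional. By Glimm's halving lemma, it is nonzero on some $M_N$-cone. Hence \textit{$I$ is generated by the heights of the $M_N$-cones in $B$}. By Proposition \ref{glue} (3), the ideals generated by the elements $(h-\eta)_+$, for such heights $h$ and $\eta>0$, form a directed family whose union is dense in $I$.

\begin{lem}\label{divide}
For $a\in I_+$, $\ve>0$ and $N\ge1$, there is $y\in\Cu(B)$ with $Ny\le1$ and $[(a-\ve)_+]\le2Ny$.
\end{lem}
\begin{proof}
We may assume $N\ge2$. Put $x=[(a-\ve)_+]$. There are a height $h$ of an $M_N$-cone, a number $\eta>0$ and an integer $n$ with $x\le n[p]$, where $p=(h-\eta)_+$. Put $d=(\eta-h)_+$. Since $x\le1$ and $[d]\le1$, the inequalities \eqref{winter} give
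\[x\le x[h^{\vee n}]+x[d]^n\le[h^{\vee n}]+n[p][d]^{n-1}\le2[h^{\vee n}].\]
As $h^{\vee n}$ is the height of an $M_N$-cone, its class has the form $Ny$.
\end{proof}

\begin{lem}\label{compare}
Let $h\in B$ be a positive contraction such that $(h-\hf)_+$ is full and $\tau(h)\ge0.99$ for all tracial states $\tau$. Then $2[(\hf-h\vee h)_+]\le[(h\vee h-\hf)_+]$.
\end{lem}
\begin{proof}
Put $a_0=(\frac23-h)_+$, $a=(\hf-h)_+=(a_0-\frac16)_+$ and $b=(h-\hf)_+$. Then $a_0\in I$, and every tracial state satisfies $d_\tau(a_0)\le0.03$ and $d_\tau(b)\ge0.98$. By (C4), $4N[a]\le N[b]$ for some $N$. Take $y$ from Lemma \ref{divide} with $Ny\le1$ and $[a]\le2Ny$. Then
\[2[a]^2\le4N[a]y\le N[b]y\le[b],\]
which implies the assertion.
\end{proof}

\subsection{Construction of cones}

In this subsection we assume that $D\otimes\Oi$ absorbs $E$, and that there is a morphism $E\to M_\tau$ for every extreme $\tau$. By Kaplansky's density theorem and Lemma \ref{lift},
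\begin{equation}\label{local}
\text{for each extreme $\tau$ there is an admissible sequence with }\tau(h_\nu)\to1.
\end{equation}
We fix a morphism $\rho\colon E\to D\otimes\Oi$. Representing $\Oi$ unitally on $\ell^2$, we regard $\rho$ as a map into $\mathcal M(D\otimes\K)$. In the next three lemmas, $F$ is a finite set of contractions in $E$ and $\delta,\ve>0$.

\begin{lem}\label{characters}
There is an $(F,\delta)$-cone $\psi$ with $\chi(\psi(1))\ge1-\ve$ for all characters $\chi$ of $B$.
\end{lem}
\begin{proof}
We may assume that $B$ has a character and that $\ve<\min(1,\delta/4)$.

We first show that each character $\chi$ extends uniquely to a character $\chi'$ of $(D\otimes E)^G$. The inclusion $D\otimes\Oi\to D\otimes E\otimes\Oi$ is approximately unitarily equivalent to an isomorphism, by Proposition \ref{szabo} (2). So an ideal of $(D\otimes E)^G$ is determined by its intersection with $B$. This proves uniqueness. Next let $\psi_\nu\colon E\to D$ be approximate cones as in \eqref{local} for $\chi$. Every limit point of the functionals $\chi\circ(\id\otimes\psi_\nu)$ on $(D\otimes E)^G$ is a character extending $\chi$. Thus $\chi'$ exists, and these functionals converge to it. The map $\chi\mapsto\chi'$ is continuous, being the inverse of a continuous bijection of compact spaces.

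Let $g\colon[0,1]\to[0,1]$ be continuous, with $g=0$ on $[0,\frac23]$ and $g=1$ on $[0.9,1]$. Choose $\delta'>0$ such that $\|[g(k),x]\|\le\delta/2$ whenever $0\le k\le1$, $\|x\|\le1$ and $\|[k,x]\|\le\delta'$. In $D\otimes E\otimes\Oi$, the morphism $\rho$ is approximately unitarily equivalent to the inclusion of the middle factor. Conjugating $1\otimes e_{11}$ by a suitable invariant unitary, we get a projection $q\in(D\otimes E)^G\otimes\K$ with
\[q\sim1\otimes e_{11},\qquad\|[q,\rho(x)]\|\le\delta'\quad(x\in F).\]

By the second paragraph and compactness, there are equivariant c.p.c.\ maps $\psi_1,\dots,\psi_r\colon E\to D$ such that the open sets
\[\{\chi\mid\|\chi((\id\otimes\psi_i)(q))-\chi'(q)\|<0.1\}\]
cover the character space. Lift a subordinate partition of unity to elements $f_i\in B_+$ with $\sum f_i\le1$, and put
\[k=\sum_i(\id\otimes\psi_i)(q)\otimes f_i\in(D^{\otimes3})^G\otimes\K.\]
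Then $k$ is the image of $q$ under a c.p.c.\ bimodule map over the first copy of $D$ and over $\K$. Hence $\|[k,\rho(x)]\|\le\delta'$ for $x\in F$. Also $\|\chi(k)-\chi'(q)\|\le0.1$ for all $\chi$. It follows that each $\chi(g(k))$ is a rank one projection, and that $(k-\hf)_+\precsim1$ modulo $I$.

Let $h$ be a strictly positive contraction of $I$. Since $[g(k)]\ll[(k-\hf)_+]$, fact (C2) gives $\eta>0$ and $n$ with $[g(k)]\le1+n[p]$, where $p=(h-\eta)_+$. Put $d=(\eta-h)_+$ and $c=g(k)\otimes(d/\eta)^{\otimes n}$. By \eqref{winter},
\[[c]\le[d]^n+n[p][d]^{n-1}\le1.\]
By (C1), there is $z\in(D^{\otimes(n+3)})^G\otimes\K$ with $z=(1\otimes e_{11})z$ and $z^*z=(c-\ve)_+$. Define $\psi(x)=z\rho(x)z^*$, which lies in $D^{\otimes(n+3)}\otimes e_{11}\cong D$. Then
\[\psi(x)\psi(y)-\psi(1)\psi(xy)=z[\rho(x),z^*z]\rho(y)z^*\]
has norm at most $\delta/2+2\ve\le\delta$ for $x,y\in F$. Finally, $\chi(d/\eta)=1$, so $\chi(c)$ is a rank one projection. Hence $\chi(\psi(1))=\operatorname{Tr}\chi(z^*z)=1-\ve$.
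\end{proof}

\begin{lem}\label{traces}
Let $Y$ be a compact set of extreme tracial states of $B$ containing no character. Then there is an $(F,\delta)$-cone $\psi$ with $\tau(\psi(1))\ge1-7\ve$ for all $\tau\in Y$.
\end{lem}
\begin{proof}
We may assume $\ve<1/7$. By \eqref{local}, there are $(F,\delta)$-cones $\psi_1,\dots,\psi_r$, with $h_i=\psi_i(1)$, such that each $\tau\in Y$ satisfies $\tau(h_i)>1-\ve$ for some $i$. Fix $N\ge r/\ve$.

No $\tau\in Y$ vanishes on $I$. By compactness, there are a height $h$ of an $M_N$-cone and $\eta,c>0$ with $\tau((h-\eta)_+)\ge c$ on $Y$. By Lemma \ref{points} (1), the height $\min(1,h^{\vee n}/\eta)$ has trace at least $1-(1-c)^n$ on $Y$. Thus there is an order zero map $\phi\colon M_N\to B$ with $\tau(\phi(1))\ge1-\ve$ on $Y$.

Let $a_i$ be the average of $n$ copies of $h_i$. We place all $rn$ copies in different tensor factors, so the $a_i$ commute. Under $\tau\in Y$ we regard them as random variables. By Lemma \ref{points} (1), $a_i$ has mean $\tau(h_i)$ and variance at most $1/n$. Choose $n$ so large that, for all $\tau\in Y$, the event
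\begin{equation}\label{event}
|a_i-\tau(h_i)|<\ve\quad\text{for all }i
\end{equation}
has probability at least $1-\ve$.

Put $c_l=1-3\ve+l\ve/N$ for $1\le l\le N$, and $\gamma=\ve/(2N)$. Let $g\colon\R\to[0,1]$ be continuous, with $g=0$ on $(-\infty,0]$ and $g=1$ on $[\gamma,\infty)$. Define
\[f_{i,l}=g(a_i-c_l)\prod_{j<i}g(c_l-a_j),\qquad f_i=\sum_l\phi(e_{ll})\otimes f_{i,l}.\]
The $f_i$ are mutually orthogonal invariant positive contractions. Hence $\psi=\sum_i\psi_i\otimes f_i$ is again an $(F,\delta)$-cone. Its height satisfies
\[\tau(\psi(1))=\tau(\phi(1))\cdot\frac1N\sum_l\tau\Bigl(\sum_i\tau(h_i)f_{i,l}\Bigr).\]

Consider an outcome in the event \eqref{event}. Then some $a_i$ exceeds $1-2\ve\ge c_l$. For all but at most $r$ values of $l$, we have $|a_i-c_l|\ge\gamma$ for all $i$. For such $l$, the first $i$ with $a_i>c_l$ has $f_{i,l}=1$ and $\tau(h_i)>1-4\ve$. Therefore
\[\tau(\psi(1))\ge(1-\ve)^2(1-r/N)(1-4\ve)\ge1-7\ve.\qedhere\]
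\end{proof}

\begin{lem}\label{full}
Let $J$ be an ideal of $B$ with $I+J=B$. Then there is an $(F,\delta)$-cone $\psi$ such that $(\psi(1)-\hf)_+$ and $J$ together generate $B$.
\end{lem}
\begin{proof}
Take a diagonal positive contraction $k\in M_N\subset\K$ with $k_{11}=1$ such that $\psi_0=k^{1/2}\rho(\cdot)k^{1/2}\colon E\to D\otimes M_N$ is an $(F,\delta)$-cone. Such $k$ is found in a quasicentral approximate unit, and we may assume $N\ge2$. Since $I+J=B$, after reparametrization there is an order zero map $\phi\colon M_N\to B$ such that $(\phi(e_{11})-\hf)_+$ and $J$ generate $B$. Then $\psi=(\id\otimes\phi)\circ\psi_0$ is an $(F,\delta)$-cone with $\psi(1)\ge1\otimes\phi(e_{11})$. So every representation of $B$ that kills $(\psi(1)-\hf)_+$ also kills $(\phi(e_{11})-\hf)_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
The conditions for absorption are clearly necessary. Assume that they hold.

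By Lemma \ref{characters}, there is an admissible sequence $(h'_\nu)$ with $\chi(h'_\nu)>0.99$ for all characters $\chi$ and all $\nu$. Let $Y_\nu$ be the set of extreme tracial states with $\tau(h'_\nu)\le0.99$. Lemma \ref{traces} gives an admissible sequence $(h''_\nu)$ with $\tau(h''_\nu)\ge0.99$ on $Y_\nu$. Lemma \ref{full} gives an admissible sequence $(h'''_\nu)$ such that $(h'_\nu-\hf)_+$ and $(h'''_\nu-\hf)_+$ generate $B$.

Each $h_\nu=h'_\nu\vee h''_\nu\vee h'''_\nu$ satisfies the assumptions of Lemma \ref{compare}. By Proposition \ref{glue}, the sequence $(h_\nu\vee h_\nu)$ is admissible, and it satisfies \eqref{small} for $W=\C^2$. Since $\Oi$ embeds unitally in $\cT_{\C^2}$, there is a morphism $E\to D\otimes\cT_{\C^2}$. Theorem \ref{criterion} shows that $D$ absorbs $E$.

For the last assertion, the stated conditions are clearly necessary. If they hold, then $D$ and $E$ absorb each other by what we have just proved.
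\end{proof}

\section{The case of the circle group}

In this section $G=\T$, and we use the notation of the Introduction. Our goal is the following theorem.

\begin{thm}\label{circle}
Suppose that the actions on $D$ and $E$ are faithful. Then $D$ and $E$ are conjugate if and only if there is a unit-preserving $KK^\T$-equivalence between them, $X_D=X_E$, $D^\pm\cong E^\pm$ and $\Gamma_D^\pm=\Gamma_E^\pm$.
\end{thm}

From now on the action on $D$ is faithful. The set of $j$ with $D(j)\ne0$ is symmetric, generates $\Z$, and is closed under addition because $D\cong D\otimes D$. So $D(j)\neq0$ for all $j$. Note also that $J_i\otimes J_j\subset J_{i+j}$. Statements about the sign $+$ give statements about the sign $-$ on reversing the action.

\subsection{Ground states}

For a nuclear $\T$-algebra $A$, let $\mathbb E^+$ be the composition $A\to A^\T\to A^+$. Let $\cF_A$ be the Hilbert $A^+$-module obtained from $A$ and the inner product $\mathbb E^+(x^*y)$. It is graded by the images $\cF_{A,j}$ of the spaces $A(j)$, and $\cF_{A,j}\ne0$ exactly when $j\in\Gamma_A^+$. The algebra $A$ acts covariantly on $\cF_A$. The class $\Omega$ of $1$ generates $\cF_{A,0}\cong A^+$.

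For two such algebras, the ideal $I^+$ of $(A\otimes A')^\T$ contains $A(j)\otimes A'(-j)$ for $j\ne0$, as well as the ideals $I^+$ of the two factors. On the other hand, it kills the degree zero part of $\cF_A\otimes\cF_{A'}$. It follows that
\begin{equation}\label{tensor}
(A\otimes A')^+=A^+\otimes A'^+,\qquad\cF_{A\otimes A'}=\cF_A\otimes\cF_{A'},\qquad\Gamma^+_{A\otimes A'}=\Gamma_A^++\Gamma_{A'}^+.
\end{equation}

\begin{lem}\label{fock}
Suppose that $D^+\ne0$.
\begin{itemize}
\item[$(1)$] $D^+$ is strongly self-absorbing, and $\Gamma_D^+$ is a cofinite submonoid of $\Z_{\ge0}$.
\item[$(2)$] $\cF_{D,j}\cong\ell^2\otimes D^+$ for every nonzero $j\in\Gamma_D^+$.
\item[$(3)$] Every element of $\mathcal L(\cF_D)$ is the $*$-strong limit of a bounded sequence in $D$.
\end{itemize}
\end{lem}
\begin{proof}
(1) The functor $A\mapsto A^+$ preserves approximate unitary equivalence by invariant unitaries. So \eqref{tensor} shows that $D^+$ is strongly self-absorbing and that $\Gamma_D^+$ is a monoid. Since $D$ is simple, $D(1)$ acts nontrivially on $\cF_D$. Hence $\Gamma_D^+$ contains two consecutive integers, and is cofinite.

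(2) Take $x\in D(j)$ with $a=\mathbb E^+(x^*x)\ne0$. Identify $D$ with $D^{\otimes\infty}$, and let $x_i$ and $a_i$ be the copies in the $i$-th factor. The vectors $x_i\Omega$ are mutually orthogonal, with $\langle x_i\Omega,x_i\Omega\rangle=a_i$. The $a_i$ are approximately unitarily equivalent in the simple unital algebra $D^+$. So there is $N$ such that the submodule generated by any $N$ of these vectors contains a vector $\zeta$ with $\langle\zeta,\zeta\rangle=1$.

Using consecutive blocks of length $N$, we get an orthonormal sequence in $\cF_{D,j}$. A vector coming from finitely many tensor factors is orthogonal to all but finitely many terms of this sequence. The sequence therefore spans a complemented copy of $\ell^2\otimes D^+$, and Kasparov's stabilization theorem applies.

(3) The limits in question form the range of a $*$-homomorphism defined on a $\Cstar$-algebra of sequences. So they form a $\Cstar$-algebra, and contractions in it are limits of contractions. Let $(e_n)$ be an approximate unit of $I^+$. Then $e_n\Omega=0$, and $e_nx\to x$ for $x\in D(j)$ with $j>0$. Thus $1-e_n$ converges to the projection $P$ onto $\cF_{D,0}$. The operators $xPy^*$ with $x,y\in D$ densely span $\K(\cF_D)$. A diagonal argument now gives all of $\mathcal L(\cF_D)$.
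\end{proof}

\subsection{Ideals and traces}

\begin{lem}\label{dichotomy}
\begin{itemize}
\item[$(1)$] If $\tau$ is an extreme tracial state of $B$, then $\tau$ vanishes on $I^+$ or on $I^-$, or $\tau\circ\mathbb E$ is $\beta$-KMS for some $\beta\in\R$.
\item[$(2)$] A maximal ideal of $B$ is $I^+$, $I^-$ or $0$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Let $x\in D(i)$ and $y\in D(j)$ with $i,j>0$. The element $z=x^{\otimes j}\otimes(y^*)^{\otimes i}$ is invariant. Since $\tau(z^*z)=\tau(zz^*)$, Lemma \ref{points} (1) gives
\begin{equation}\label{ratio}
\tau(x^*x)^j\,\tau(yy^*)^i=\tau(xx^*)^j\,\tau(y^*y)^i.
\end{equation}
If $\tau(x^*x)$ and $\tau(xx^*)$ are both nonzero for some $x$, then \eqref{ratio} is the KMS condition for all $y$. If $\tau(x^*x)\ne0=\tau(xx^*)$ for some $x$, then $\tau(yy^*)=0$ for all $y$, so $\tau$ vanishes on $I^+$. In the opposite case it vanishes on $I^-$. If both numbers vanish for every $x$, it vanishes on both ideals.

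(2) Let $\mathfrak m$ be maximal, and let $\tau$ be the indicator function of $B\setminus\mathfrak m$. By Lemma \ref{points} (2), the equation \eqref{ratio} still holds. So $\mathfrak m$ contains $I^+$ or $I^-$, or else $y^*y\in\mathfrak m$ is equivalent to $yy^*\in\mathfrak m$ for all homogeneous $y$. In the first case we have equality, because a nonzero $D^\pm$ is simple. In the second case, the invariant closed left ideal $\{y\in D\mid\mathbb E(y^*y)\in\mathfrak m\}$ is self-adjoint. It is then a proper ideal of $D$, so it is zero, and $\mathfrak m=0$.
\end{proof}

\begin{lem}\label{deep}
There is $k\ge1$ such that $a^{\otimes k}\in J_1\cap J_{-1}$ for all $a\in I^+\cap I^-$.
\end{lem}
\begin{proof}
Choose $k$ so that each nonempty $\Gamma_D^\pm$ contains all integers $\ge k-1$. The element $a^{\otimes k}$ lies in both $\overline{\sum_{i\ge k}J_{-i}}$ and $\overline{\sum_{j\ge k}J_j}$. It therefore suffices to show that $J_{-i}\cap J_j\subset J_1\cap J_{-1}$ for $i,j\ge k$.

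By Lemma \ref{dichotomy} (2) and the choice of $k$, no maximal ideal contains $J_{i+1}+J_{1-j}$. Write $1=c+c'$ with $c\in J_{i+1}$ and $c'\in J_{1-j}$. For $b\in J_{-i}\cap J_j$ we get $b\otimes1=b\otimes c+b\otimes c'\in J_1$, and so $b\in J_1$. The same argument with $J_{i-1}+J_{-1-j}$ gives $b\in J_{-1}$.
\end{proof}

For KMS states we use Connes' theorems \cite{Co1,Co2}: the injective II$_\infty$ factor with separable predual is unique, and two aperiodic automorphisms of it with the same module are outer conjugate.

\begin{lem}\label{kms}
Let $\vp$ be a $\beta$-KMS state of $D$, and suppose that $\beta\in X_E$. Then there is a morphism $E\to\pi_\vp(D)''$.
\end{lem}
\begin{proof}
If $\vp'$ is another $\beta$-KMS state, then $\vp\otimes\vp'$ is $\beta$-KMS, and so is unchanged under conjugation by invariant unitaries. Proposition \ref{szabo} (2) gives $\vp=\vp'$. In particular $\vp\otimes\vp$ corresponds to $\vp$ under $D\otimes D\cong D$. By Lemma \ref{points} (1), $\vp|_B$ is extreme.

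Put $M=\pi_\vp(D)''$. The state $\vp$ is faithful on $M$, so $M^\T$ is a finite injective factor. If it were finite dimensional, Lemma \ref{points} (3) would give $B=\C$. The action would then be ergodic, and $D$ would be commutative. This is impossible, so $M^\T$ has type II$_1$.

Put $\widetilde M=M\bar\otimes B(\ell^2\Z)$, where $\T$ acts on $\ell^2\Z$ by the regular representation. The algebra $\widetilde M^\T\cong M\rtimes\T$ is a factor, because its diagonal corners are copies of $M^\T$ and consecutive corners are linked by $D(1)\ne0$. The projections $1\otimes e_{nn}$ have traces forming a geometric progression with ratio $e^{-\beta}$. So $\widetilde M^\T$ is the injective II$_\infty$ factor, and the shift induces an automorphism $\theta$ of module $e^{-\beta}$. We have $\widetilde M=\widetilde M^\T\rtimes_\theta\Z$, and the $\T$-action is the dual action. If $\beta\ne0$, then $\theta$ is clearly aperiodic. If $\beta=0$, then $\vp$ is the unique tracial state of $D$. So $\widetilde M$ is a factor, and again $\theta$ is aperiodic.

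All this applies equally to the faithful strongly self-absorbing algebra $E\otimes D$ with its $\beta$-KMS state $\omega\otimes\vp$, where $\omega$ is a $\beta$-KMS state of $E$. By Connes' theorems, there is an equivariant isomorphism
\[\pi_\omega(E)''\bar\otimes\widetilde M\cong\widetilde M.\]
On the left, the subalgebra $1\otimes M^\T\bar\otimes\ell^\infty(\Z)$ is invariant, commutes with $E$, and contains projections of every finite trace. Choose such a projection $p$ whose image has the same trace as $1\otimes e_{00}$. These two projections are equivalent in $\widetilde M^\T$. Thus $x\mapsto xp$ gives a morphism $E\to M$.
\end{proof}

\subsection{Proof of Theorem \ref{circle}}

Let $\cO$ denote the Cuntz algebra with generating isometries $s_1,s_2,\dots$ and the action $s_i\mapsto z^{j_i}s_i$, where every integer occurs infinitely often among the $j_i$. This is the model action of Gabe and Szab\'o. We use the following results from \cite[Section 3, Corollaries 6.4 and 6.8]{GS}. The action on $\cO$ is strongly self-absorbing and $KK^\T$-equivalent to $\C$ through the unit. An action on a unital Kirchberg algebra is isometrically shift-absorbing if and only if it absorbs $\cO$. Two such actions are conjugate if there is a unit-preserving $KK^\T$-equivalence between them.

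\begin{proof}[Proof of Theorem \ref{circle}]
The conditions are clearly necessary. Assume that they hold. By symmetry it suffices to show that $D$ absorbs $E$. We check the two conditions of Theorem \ref{reduction}.

If $D^+\ne0$, then Lemma \ref{fock} (2) shows that $\cF_E$ and $\cF_D$ are isomorphic as graded modules, over an isomorphism $E^+\cong D^+$. We obtain a unital equivariant $*$-homomorphism
\begin{equation}\label{ground}
E\to\mathcal L(\cF_D).
\end{equation}

\medskip
\noindent\textit{Step 1. There is a morphism $E\to M_\tau$ for each extreme $\tau$.}
Suppose that $\tau$ vanishes on $I^+$. Then the GNS space of $\tau\circ\mathbb E$ is $\cF_D\otimes_{D^+}L^2(D^+,\tau)$. By Lemma \ref{fock} (3), $\mathcal L(\cF_D)$ acts on it by elements of $M_\tau$, and we use \eqref{ground}. The case of $I^-$ is symmetric. The remaining case of Lemma \ref{dichotomy} (1) is covered by Lemma \ref{kms}.

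\medskip
\noindent\textit{Step 2. $D\otimes\Oi$ absorbs $E$.}
Let $W$ be the four dimensional representation with weights $0,0,1,-1$, and let $S_1,S_2,S_+,S_-$ be the corresponding isometries in $\cT_W$. Sending $s_i$ to $S_1^iS_2S_\pm^{|j_i|}$, with the sign of $j_i$, defines a morphism $\cO\to\cT_W$. By the Gabe--Szab\'o theorem, $E\otimes\cO$ is conjugate to $D\otimes\cO$. Hence there is a morphism $E\to D\otimes\cT_W$.

If $a\in J_1\cap J_{-1}$ is positive and $b\in B$ is positive and full, then $1_W\otimes a$ lies in the ideal of $(\End(W\oplus\C)\otimes D)^\T$ generated by $1_\C\otimes b$. By (C3),
\begin{equation}\label{pi}
1_W\otimes a\precsim1_\C\otimes b\quad\text{in }(\End(W\oplus\C)\otimes D\otimes\Oi)^\T.
\end{equation}

Suppose first that $D^+=D^-=0$. Then $B$ is simple by Lemma \ref{dichotomy} (2), and \eqref{pi} holds with $a=b=1$. This gives a morphism $\cT_W\to D\otimes\Oi$, and hence a morphism $E\to D\otimes D\otimes\Oi$, as required.

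Now suppose that at least one of $D^\pm$ is nonzero. For each such sign, apply Lemma \ref{lift} to \eqref{ground}, using Lemma \ref{fock} (3). This gives an admissible sequence whose image in $D^\pm$ converges to $1$ in norm. If both signs occur, glue the two sequences. We obtain an admissible sequence $(h_\nu)$ such that, for large $\nu$,
\[(\hf-h_\nu)_+\in I^+\cap I^-,\]
and $(h_\nu-\hf)_+$ lies in no maximal ideal. Take $k$ from Lemma \ref{deep}. Then $(\hf-h_\nu^{\vee k})_+\in J_1\cap J_{-1}$, and $(h_\nu^{\vee k}-\hf)_+$ is full. By \eqref{pi}, the admissible sequence $(h_\nu^{\vee k})$ satisfies \eqref{small} in $D\otimes\Oi$. Theorem \ref{criterion} shows that $D\otimes\Oi$ absorbs $E$.
\end{proof}

\subsection{Applications and examples}

Theorem \ref{circle} also decides when $D$ absorbs another action $E$. One compares $D$ with $D\otimes E$, using \eqref{tensor} and the equality $X_{D\otimes E}=X_D\cap X_E$. Taking $E=\cZ$, $\Oi$ and $\cO$ gives the following. In (1) we use Winter's theorem \cite{Wi} for $D^\pm$.

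\begin{cor}
Let $D$ be a faithful strongly self-absorbing $\T$-algebra.
\begin{itemize}
\item[$(1)$] $D$ is equivariantly $\cZ$-stable if and only if neither $D^+$ nor $D^-$ is $\C$.
\item[$(2)$] $D$ is equivariantly $\Oi$-stable if and only if $X_D=\emptyset$ and each of $D^\pm$ is zero or purely infinite.
\item[$(3)$] $D$ is an isometrically shift-absorbing action on a Kirchberg algebra if and only if $X_D=\emptyset$ and $D^+=D^-=0$.
\end{itemize}
\end{cor}

We end with two examples, which show that neither the semigroups nor the algebras $D^\pm$ can be dropped from the invariant.

\begin{ex}\label{UHF}
Let $P=\sum_{j=0}^da_jt^j$ have nonnegative integer coefficients, with $a_0a_d\ne0$ and $\gcd\{j\mid a_j\ne0\}=1$. Let $V_P$ be the representation with character $P$, and put $D_P=\End(V_P)^{\otimes\infty}$. This action is faithful and strongly self-absorbing, with $X_{D_P}=\R$ and
\[D_P^+=M_{a_0^\infty},\qquad D_P^-=M_{a_d^\infty}.\]
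The monoids $\Gamma^+$ and $\Gamma^-$ are generated by the numbers $j$ and $d-j$, respectively, with $a_j\ne0$. Theorem \ref{circle} characterizes $D_P$ among all strongly self-absorbing circle actions. In particular, any such action with the same invariant is of product type and has an AF crossed product.

Now take $P=(1+t^2)(1+t^3)$ and $Q=(1+t)P$. Both $D_P$ and $D_Q$ are actions on the CAR algebra, with $D^\pm=\C$ and $X=\R$. Since $1+t$ divides $P$, we have $S_{D_P}=S_{D_Q}$, and the two actions are unitally $KK^\T$-equivalent by \cite[Section 6]{IO}. They are not conjugate, because $1$ belongs to $\Gamma^\pm_{D_Q}$ but not to $\Gamma^\pm_{D_P}$.
\end{ex}

\begin{ex}
Let $p_0,p_1\in\Oi$ be nonzero orthogonal projections with $[p_0]=1$ and $[p_1]=0$ in $K_0(\Oi)$. Let $\T$ act on $A=(p_0+p_1)\Oi(p_0+p_1)$ by $\operatorname{Ad}(p_0+zp_1)$. As in the construction of the model actions in \cite[Section 3]{IO}, $D=A^{\otimes\infty}$ is strongly self-absorbing, and its unit gives a $KK^\T$-equivalence with $\C$. Here $X_D=\emptyset$ and $\Gamma_D^\pm=\Z_{\ge0}$, while
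\[D^+\cong(p_0\Oi p_0)^{\otimes\infty}\cong\Oi,\qquad D^-\cong(p_1\Oi p_1)^{\otimes\infty}\cong\mathcal O_2.\]
Reversing the action exchanges $D^+$ and $D^-$ and leaves the rest of the invariant unchanged. So this action on $\Oi$ is not conjugate to its reverse, although both are $KK^\T$-equivalent to $\C$.
\end{ex}

\end{document}
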